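\documentclass{amsart}
\usepackage{amsfonts,amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\CPb}{\overline{\mathbb{CP}}{}^2}
\DeclareMathOperator{\Int}{int}

\begin{document}
\setlength\parskip{0.5em plus 0.1em minus 0.2em}

\title{Exotic unknots and involutions in domains of $\R^4$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The smooth unknotting conjecture predicts that a topologically unknotted smooth $2$-sphere in $\R^4$ is smoothly unknotted. We show that the corresponding statement is false in a compact domain $M \subset \R^4$ homotopy equivalent to $S^2$, and in an open subset $\Omega \subset \R^4$ homeomorphic to $\R^4$. In both manifolds the unknot, and indeed every $2$-knot, has infinitely many exotic copies. Branched covers then give infinitely many exotic copies of the involution exchanging the summands of $M \# M$ or $\Omega \# \Omega$, each with fixed set a $2$-sphere, and likewise for cyclic groups of every order. The conjecture for the standard $\R^4$ is not settled here.
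\end{abstract}

\maketitle

\section{Introduction}

A $2$-sphere in a $4$-manifold is {\em smoothly unknotted} if it bounds a smooth $3$-ball and {\em topologically unknotted} if it bounds a locally flat one. By an {\em exotic unknot} we mean a smooth $2$-sphere with the second property but not the first. A smooth $2$-sphere in $S^4$ is topologically unknotted exactly when its group is $\Z$ \cite[Theorem 11.7A]{fq}, so the smooth unknotting conjecture says that $S^4$, or equivalently $\R^4$, contains no exotic unknot.

The analogous statement for non-orientable surfaces is false. Miyazawa \cite{mi} found exotic copies of the standard $\mathbb{RP}^2 \subset S^4$ by means of Real Seiberg--Witten theory, and Baraglia \cite{bar} turned this into a general source of exotic surfaces and involutions. In both papers it is the addition of a projective plane that makes the examples topologically standard. The surfaces are therefore never spheres, and the involutions acquire a summand $\CPb$. In this paper we produce exotic spheres, and exotic involutions fixing a sphere, in manifolds which are subsets of Euclidean space.

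\subsection{Exotic spheres and exotic group actions}

An {\em exotic copy} of a smooth surface is a smooth surface which is topologically but not smoothly isotopic to it. An {\em exotic copy} of a smooth group action is a smooth action which is conjugate to it by a homeomorphism but by no diffeomorphism. A {\em $2$-knot} is a smooth oriented $2$-sphere $J \subset S^4$. Placing $J$ in a coordinate ball gives a {\em local copy} of $J$ in any connected oriented $4$-manifold.

\begin{theorem}\label{thm:main}
There is a compact smooth $4$-manifold $M \subset \R^4$ homotopy equivalent to $S^2$, and an open set $\Omega \subset \Int M$ homeomorphic to $\R^4$, with the following property. For every $2$-knot $J$ there are smooth $2$-spheres $J_0, J_1, J_2, \dots$ in $\Omega$ such that:
\begin{itemize}
\item[(1)] $J_0$ is a local copy of $J$, and each $J_k$ is carried to $J_0$ by a topological ambient isotopy with compact support in $\Omega$.
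\item[(2)] Let $W$ be $\Omega$, $M$ or $M \# Q$, where $Q$ is any closed, simply connected, smooth $4$-manifold with $b_+(Q) = 0$. If $k \neq l$, no diffeomorphism of $W$ takes $J_k$ to $J_l$.
\item[(3)] In $\R^4$, each $J_k$ is smoothly isotopic to $J_0$.
\end{itemize}
\end{theorem}

The case where $J$ is trivial reads as follows.

\begin{corollary}\label{cor:unknot}
The manifolds $M$ and $\Omega$ each contain infinitely many pairwise inequivalent exotic unknots.
\end{corollary}

Write $\Sigma_n(J)$ for the $n$-fold cyclic cover of $S^4$ branched over $J$. Summing in a copy of $W$ at each point of a free orbit gives an action of $\Z_n$ on $\Sigma_n(J) \# nW$ with fixed set a $2$-sphere. We call this the {\em standard action}.

\begin{theorem}\label{thm:actions}
Let $W$ be as in Theorem \ref{thm:main}, let $J$ be a $2$-knot and let $n \ge 2$. The standard action of $\Z_n$ on $\Sigma_n(J) \# nW$ has infinitely many exotic copies, no two of which are smoothly conjugate. In particular this holds for the involution exchanging the summands of $W \# W$.
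\end{theorem}

These results fall short of disproving the unknotting conjecture. By Theorem \ref{thm:main} (3) our exotic unknots become trivial in $\R^4$, and $\Omega$ is an exotic $\R^4$ (Remark \ref{rem:limits}). What they show is that the conjecture cannot be proved by an argument valid in every simply connected, or even every contractible, domain of $\R^4$.

Exotic unknots were already known in certain closed $4$-manifolds with indefinite intersection form \cite{bbmt,tor}, as were their analogues of genus one \cite{hs}. There the surfaces are distinguished by the Seiberg--Witten invariants of closed manifolds obtained by surgery along them. Inside Euclidean space one has exotic discs in $B^4$ \cite{hay} and exotic proper planes in $\R^4$ \cite{gom}. The recent preprint \cite{bru} obtains exotic unknots among covering links of Brunnian links in $S^4$, under a standing assumption which we do not use. We know of no earlier unconditional example of an exotic unknot in a simply connected domain of $\R^4$.

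\subsection{Inseparable cobordisms}

Call a closed, oriented, smooth $4$-manifold $Q$ {\em negative} if $b_1(Q) = b_+(Q) = 0$. The construction needs one input.

\begin{definition}\label{def:insep}
Let $Z$ be a compact, oriented, simply connected, smooth $4$-manifold with two boundary components $Y_-$ and $Y_+$. We call $Z$ an {\em inseparable cobordism} if:
\begin{itemize}
\item[(1)] $Y_-$ is an integral homology sphere.
\item[(2)] $Z$ embeds smoothly in $S^4$.
\item[(3)] For every negative $Q$, no smoothly embedded $3$-sphere in $Z \# Q$ separates $Y_-$ from $Y_+$.
\end{itemize}
\end{definition}

The proof has three steps.

\noindent {\bf 1. Existence.} We find a knot in the boundary of the Akbulut cork which normally generates the fundamental group and is slice both before and after the cork twist. The trace of $0$-surgery on it is an inseparable cobordism $Z$.

\noindent {\bf 2. Drilling an arc.} Put a local copy of $J$ in $Z$ and remove an arc from $Y_-$ to $Y_+$ which winds $k$ times around it. The resulting manifold $M$ does not depend on $k$, but the knot $J_k \subset M$ does. Topologically $M$ is a boundary connected sum, and this makes all the $J_k$ topologically isotopic.

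\noindent {\bf 3. Reading off $k$.} For a prime power $n$, the boundary components of the $n$-fold branched cover of $(M, J_k)$ can be separated from each other by smooth $3$-spheres if and only if $n$ divides $k$.

Several of these ideas have precedents. Corks were detected in branched covers of surfaces by Hayden \cite{hay}. Connected sum decompositions which exist only topologically go back to Freedman \cite{fr}; see also \cite{klt}. The device of embedding a covering space back into one of its chambers is from Davis--Hayden--Huang--Ruberman--Sunukjian \cite{dhhrs}. Integer parameters are also recovered from cyclic branched covers in \cite{bru}.

\subsection{Structure of the paper}

Section \ref{sec:slice} constructs knots which are slice in two given contractible manifolds, and Section \ref{sec:insep} uses them to build an inseparable cobordism. Section \ref{sec:top} defines $M$, $\Omega$ and the knots $J_k$ and treats the topological side. Branched covers are analysed in Section \ref{sec:covers}. Section \ref{sec:exotic} proves Theorems \ref{thm:main} and \ref{thm:actions}.

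Manifolds are oriented throughout, and smooth unless we say otherwise. We often use the fact that homotopic collections of disjoint arcs or circles in a $4$-manifold are ambiently isotopic.

\section{Knots which are slice in two fillings}\label{sec:slice}

A link in the boundary of a $4$-manifold $C$ is {\em slice in $C$} if its components bound disjoint smooth discs in $C$. A {\em $2$-handlebody} is a compact $4$-manifold built from handles of index at most $2$.

\begin{lemma}\label{lem:slice}
Let $C$ be a contractible $2$-handlebody. The belt circles of its $2$-handles normally generate $\pi_1(\partial C)$. Moreover, every finite list of free homotopy classes in $\partial C$ is represented by a link which is slice in $C$.
\end{lemma}
\begin{proof}
Turned upside down, $C$ is obtained from a collar on $\partial C$ by attaching $2$-handles along the belt circles, followed by handles of index $3$ and $4$. The first claim follows because $\pi_1(C) = 1$.

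Write each of the given classes as a non-empty product of conjugates of belt circles and their inverses. For every factor take a separate parallel copy of the corresponding belt circle. These copies bound disjoint parallel copies of the cocores. A product with $r$ factors is represented by joining its $r$ circles with $r-1$ bands, and all bands can be chosen disjoint. The cocores together with the bands, pushed into the interior, are the required discs.
\end{proof}

\begin{proposition}\label{prop:both}
Let $C_1, C_2$ be contractible $2$-handlebodies whose boundaries are identified with the same $3$-manifold $Y$. Then every free homotopy class in $Y$ contains a knot which is slice in both $C_1$ and $C_2$.
\end{proposition}
\begin{proof}
As $Y$ is a homology sphere, the given class is represented by $f|_{\partial F}$ for some map $f : F \to Y$, where $F$ is a compact oriented surface of genus $g$ with one boundary component. Draw $F$ as a disc with $2g$ bands in the usual way. Let $a_1, b_1, \dots, a_g, b_g$ be the standard curves, each running over one band. The $a_i$ are pairwise disjoint, and so are the $b_i$. Since $F$ is a thickened graph, we may homotope $f$ to an embedding, and we identify $F$ with its image.

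By Lemma \ref{lem:slice}, the link $a = a_1 \cup \dots \cup a_g$ is homotopic to a link which is slice in $C_1$. So it can be made slice in $C_1$ by crossing changes. Each crossing change is guided by an arc. We may assume that this arc has its endpoints on the bands carrying $a$ and is otherwise disjoint from $F$. Passing one band through the other along the arc realises the crossing change. It alters neither the homotopy class of $f$ nor the link $b = b_1 \cup \dots \cup b_g$. In the same way we make $b$ slice in $C_2$ without altering $a$. Finally, we add full twists to the bands until $F$ induces the zero framing on each $a_i$ and each $b_i$. The knot $K = \partial F$ still lies in the given class.

Push the interior of $F$ into a collar of $Y$ in $C_1$, and continue the curves $a_i$ inwards by disjoint discs. Since $H_2(C_1) = 0$, these discs induce the zero framing on their boundaries. Hence we can perform ambient surgery on $F$ along them, and the result is a disc in $C_1$ bounded by $K$. Surgery along the curves $b_i$ gives such a disc in $C_2$.
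\end{proof}

\section{Inseparable cobordisms}\label{sec:insep}

We use the following known results.

\begin{itemize}
\item[(A)] (The Akbulut cork \cite{akb}, \cite[\textsection 9.3]{gs}.) There are contractible manifolds $C_1, C_2$ with common boundary $Y$, each having exactly one handle of each index $0,1,2$, and a compact manifold $N$ with boundary $-Y$, such that
\[
X_1 = N \cup_Y C_1 \cong K3 \# \CPb, \qquad X_2 = N \cup_Y C_2 \cong 3\CP^2 \# 20 \CPb.
\]
Here $C_1$ and $C_2$ are the same manifold, identified with $Y$ along the boundary in two ways. Its double is $S^4$ \cite{maz}.
\item[(B)] (\cite[Proposition 2]{kmt}.) If $X$ is closed with $b_+(X) > 1$ and has a non-zero Seiberg--Witten invariant, and $Q$ is negative, then $X \# Q$ has a non-zero Seiberg--Witten invariant.
\item[(C)] (\cite{wit}.) The $K3$ surface has a non-zero Seiberg--Witten invariant. All Seiberg--Witten invariants vanish for a connected sum of two closed manifolds which both have $b_+ > 0$.
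\end{itemize}

By Lemma \ref{lem:slice}, the belt circle of the $2$-handle of $C_1$ normally generates $\pi_1(Y)$. Proposition \ref{prop:both} gives a knot $K \subset Y$ which is homotopic to this circle and bounds discs $D_1 \subset C_1$ and $D_2 \subset C_2$. Let $Z$ be the result of attaching a $0$-framed $2$-handle to $Y \times [0,1]$ along $K \times \{1\}$. Put $Y_- = Y \times \{0\}$, and orient $Z$ so that $Y_- = Y$ as an oriented boundary component.

\begin{theorem}\label{thm:exist}
$Z$ is an inseparable cobordism.
\end{theorem}
\begin{proof}
Since $K$ normally generates $\pi_1(Y)$, the manifold $Z$ is simply connected. Both discs $D_i$ induce the zero framing on $K$. So a regular neighbourhood of $Y \cup D_i$ in $C_i$ is diffeomorphic to $Z$, by a map which is the identity on $Y$. Thus
\[
C_i = Z \cup_{Y_+} P_i, \qquad i = 1,2,
\]
where $P_i$ is the exterior of $D_i$. In particular $Z \subset C_1 \subset S^4$. This proves conditions (1) and (2) of Definition \ref{def:insep}.

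Suppose (3) fails for some negative $Q$. Then $Z \# Q = Z_- \# Z_+$ with $\partial Z_\pm = Y_\pm$. Define closed manifolds
\[
A = N \cup_Y Z_-, \qquad Q_i = Z_+ \cup_{Y_+} P_i.
\]
We have $C_i \# Q = Z_- \# Q_i$. As $C_i$ is contractible and $Q$ is negative, each $Q_i$ is negative. Gluing on $N$ gives $X_i \# Q \cong A \# Q_i$, and hence
\[
X_1 \# Q \# Q_2 \;\cong\; A \# Q_1 \# Q_2 \;\cong\; X_2 \# Q \# Q_1.
\]
The left side is the sum of $K3$ with a negative manifold, so it has a non-zero Seiberg--Witten invariant by (B) and (C). The right side is the sum of $\CP^2$ with a manifold having $b_+ = 2$, so its invariants vanish by (C). This is a contradiction.
\end{proof}

Inseparability persists when further copies of $Z$ are present.

\begin{lemma}\label{lem:copies}
Let $Z$ be an inseparable cobordism, let $Q$ be negative, and let $V = Q \# Z^0 \# \cdots \# Z^{n-1}$, where the $Z^j$ are copies of $Z$ with boundary components $Y_\pm^j$. Then no smoothly embedded $3$-sphere in $V$ separates $Y_-^0$ from $Y_+^0$.
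\end{lemma}
\begin{proof}
Choose an orientation preserving embedding $Z \subset S^4$. Each of $Y_\pm$ separates $S^4$, so the complement of $\Int Z$ consists of two disjoint manifolds, one bounded by $Y_-$ and one by $Y_+$. Use these to fill in the boundary components of $Z^j$ for all $j \neq 0$. This turns $V$ into $Q \# Z^0$. Each filling is attached along a single boundary component, so a $3$-sphere separating $Y_-^0$ from $Y_+^0$ in $V$ would still do so in $Q \# Z^0$. This contradicts Definition \ref{def:insep} (3).
\end{proof}

\section{The knots and their topological type}\label{sec:top}

Let $Z$ be an inseparable cobordism and let $I = [-1,1]$. Choose a properly embedded arc $\alpha \subset Z$ from $Y_-$ to $Y_+$, with a closed tubular neighbourhood $T = I \times D^3$. Define $M$ to be the closure of $Z \setminus T$. It is simply connected, because $\alpha$ has codimension $3$. Its boundary is $Y_- \# Y_+$, which contains the neck $I \times S^2$.

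Fix a collar $\partial M \times [0,1] \subset M$, with $\partial M = \partial M \times \{0\}$. Let $R$ be the part of the collar over the neck. Thus $R = E \times S^2$, where $E$ is the rectangle $I \times [0,1]$. We also regard $R$ as a subset of
\[
S^4 = (E \times S^2) \cup (\partial E \times D^3),
\]
oriented compatibly with $R$. There it is the exterior of the circle $\gamma = \partial E \times \{0\}$. Filling in $R$ along either horizontal side of $E$ gives a $4$-ball in $S^4$:
\[
H = R \cup (I \times \{0\} \times D^3), \qquad H' = R \cup (I \times \{1\} \times D^3).
\]
The first of these is identified with $R \cup T \subset Z$, in such a way that $\gamma \cap H = \alpha$. We will see that the second sits in $M$, but only topologically.

\subsection{The knots $J_k$}

Let $J \subset S^4$ be a $2$-knot with meridian $\mu$. For $k \ge 0$, choose an embedded circle in $S^4 \setminus J$ which is freely homotopic to $\mu^k$. An ambient isotopy of $S^4$ takes this circle to $\gamma$, and we can then push the knot radially out of $\partial E \times D^3$. The result is a sphere $J_k \subset \Int R$ with two properties:
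\begin{itemize}
\item[(K1)] $J_k$ is smoothly isotopic to $J$ in $S^4$.
\item[(K2)] In $S^4 \setminus J_k$, the circle $\gamma$ is freely homotopic to the $k$-th power of a meridian.
\end{itemize}
We take $J_0$ to be a local copy of $J$ in $\Int R$. Through the inclusion $R \subset M$, the $J_k$ become spheres in $M$.

A generic isotopy of $2$-spheres in $S^4$ misses a given point. So (K1) has the following consequence.
\begin{itemize}
\item[(K3)] The spheres $J_k$ are related by compactly supported smooth ambient isotopies of $\Int H$, and also of $\Int H'$.
\end{itemize}

\subsection{Topological splitting}

We need the following case of Boyer's classification.

\begin{theorem}[{\cite[Theorem 0.7, Proposition 0.8]{boy}}]\label{thm:boyer}
Let $V_1, V_2$ be compact, simply connected topological $4$-manifolds with connected boundaries, zero intersection forms and equal Kirby--Siebenmann invariants. Let $f : \partial V_1 \to \partial V_2$ be an orientation preserving homeomorphism which matches the spin structures induced from $V_1$ and $V_2$. Then $f$ extends to a homeomorphism $V_1 \to V_2$.
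\end{theorem}

The general theorem also asks for an isometry of $H_2$ compatible with $f$. When the forms vanish, the maps $H_2(\partial V_i) \to H_2(V_i)$ are isomorphisms, and $f$ itself supplies one.

\begin{proposition}\label{prop:top}
The inclusion $R \to M$ extends to a topological embedding $e : H' \to M$.
\end{proposition}
\begin{proof}
By \cite{fr} there is a compact contractible topological manifold $\Delta$ with boundary $Y_-$. Put $\widehat{Z} = Z \cup_{Y_-} (-\Delta)$, so that $\partial \widehat{Z} = Y_+$. Let $V_2$ be the boundary connected sum of $\Delta$ and $\widehat{Z}$, formed by attaching a $1$-handle $I \times D^3$ along the two balls $T \cap Y_\pm$. Then $\partial V_2 = \partial M$. Let $V_1$ be $M$ with the collar $\partial M \times [0,1)$ removed, and identify $\partial V_1 = \partial M \times \{1\}$ with $\partial V_2$.

Both $V_1$ and $V_2$ are simply connected. The form of $Z$ vanishes because $Z \subset S^4$, so the form of $V_1$ vanishes. Since $H_2(V_2) \cong H_2(\widehat{Z}) \cong H_2(Z)$, so does that of $V_2$. The Kirby--Siebenmann invariant of $V_1$ is zero because $V_1$ is smooth. That of $V_2$ is zero because the contributions of $\Delta$ and $-\Delta$ cancel. Finally, $Y_-$ is a homology sphere, so a spin structure on $Y_- \# Y_+$ is determined by its restriction to the punctured $Y_+$. There both $V_1$ and $V_2$ induce the restriction of the unique spin structure of $Z$.

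Theorem \ref{thm:boyer} gives a homeomorphism $V_2 \to V_1$ which is the identity on the boundary. It maps the $1$-handle to a copy of $I \times D^3$ in $V_1$ which meets $R$ exactly in $I \times S^2 \times \{1\}$, with the product identification. The union of this copy with $R$ is the required image of $H'$.
\end{proof}

Define $\Omega = e(\Int H')$. By invariance of domain it is an open subset of $\Int M$, and we give it the induced smooth structure. It is homeomorphic to $\R^4$ and contains $\Int R$. Transporting the isotopies of (K3) by $e$ gives:

\begin{corollary}\label{cor:top}
The spheres $J_k$ are related by topological ambient isotopies with compact support in $\Omega$.
\end{corollary}

\section{Branched covers}\label{sec:covers}

Let $Q$ be a closed simply connected $4$-manifold with $b_+(Q) = 0$, possibly $S^4$. Connected sums of $M$ or $Z$ with $Q$ are formed in $M$, away from $e(H')$. Let $W$ be $M \# Q$ or $\Omega$. In each case $W$ is obtained from a larger manifold $W^+$ by drilling out $\alpha$, namely
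\[
W^+ = Z \# Q \qquad \text{or} \qquad W^+ = \Omega \cup (\Int I \times D^3).
\]
In the second case $W^+$ is an open subset of $Z$, in which the interior of $\alpha$ is a proper line. In both cases $W^+$ contains $\Int H$.

By Corollary \ref{cor:top}, the pair $(W, J_k)$ is homeomorphic to $(W, J_0)$. Since $W$ is simply connected, $H_1(W \setminus J_k) \cong \Z$. So for each $n \ge 2$ there is a well-defined $n$-fold cyclic cover $\Sigma_n(W, J_k)$ of $W$ branched over $J_k$. It is homeomorphic to $\Sigma_n(J) \# nW$. In particular its interior has $n$ ends, which are permuted freely by the covering group.

\begin{definition}
A $4$-manifold is {\em fully split} if any two ends of its interior are separated by a smoothly embedded $3$-sphere.
\end{definition}

Here is a concrete description of the cover. Choose a smooth closed $4$-ball $B \subset \Int H$ which contains $J_k$ in its interior and meets $\alpha$ in a single arc $\beta$. A slightly shrunken copy of $H$ will do. By (K1), the branched cover $\widetilde{B}$ of $(B, J_k)$ is $\Sigma_n(J)$ with $n$ open balls removed. Index its boundary spheres by $\Z_n$, so that the monodromy of the meridian adds $1$. Attaching a copy of $W^+ \setminus \Int B$ to each of them gives the branched cover of $(W^+, J_k)$, which is therefore
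\begin{equation}\label{equ:cover}
\Sigma_n(J) \# nW^+.
\end{equation}
The arc $\alpha$ has $n$ disjoint lifts $\alpha_j$, $j \in \Z_n$. By (K2), the lift $\alpha_j$ which starts in the $j$-th copy of $W^+$ finishes in the $(j+k)$-th copy. Drilling these $n$ arcs out of (\ref{equ:cover}) gives $\Sigma_n(W, J_k)$.

\begin{proposition}\label{prop:split}
If $n$ divides $k$, then $\Sigma_n(W, J_k)$ is diffeomorphic to $\Sigma_n(J) \# nW$. In particular it is fully split.
\end{proposition}
\begin{proof}
The lift $\beta_j = \alpha_j \cap \widetilde{B}$ has both endpoints on the $j$-th boundary sphere of $\widetilde{B}$. Closing it up through the missing ball gives a lift of $\gamma$ to $\Sigma_n(J)$. By (K2), this lift is freely homotopic to the $(k/n)$-th power of a meridian of the branch locus, so it is null-homotopic in $\Sigma_n(J)$. Removing balls does not change the fundamental group. Hence $\beta_j$ is homotopic in $\widetilde{B}$, relative to its endpoints, to an arc in a collar of the $j$-th boundary sphere.

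An ambient isotopy of $\widetilde{B}$, fixed on the boundary, therefore moves all the $\beta_j$ into these disjoint collars. After this isotopy each $\alpha_j$ lies in the $j$-th summand $W^+$ of (\ref{equ:cover}). There it agrees with $\alpha$ outside a $4$-ball, so it is isotopic to $\alpha$ by a compactly supported isotopy. Drilling out the arcs turns each summand $W^+$ into $W$.
\end{proof}

\begin{lemma}\label{lem:qhs}
If $n$ is a power of a prime $p$, then $\Sigma_n(J)$ is negative.
\end{lemma}
\begin{proof}
This is standard. Let $t$ generate the covering group of the infinite cyclic cover of the exterior of $J$. The exterior is a homology circle, so by the Wang sequence $t-1$ is invertible on the reduced $\Z_p$-homology of this cover. The same is then true of $t^n - 1 = (t-1)^n$. Hence the $n$-fold cover of the exterior is a $\Z_p$-homology circle, and $\Sigma_n(J)$ is a $\Z_p$-homology sphere.
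\end{proof}

\begin{proposition}\label{prop:nonsplit}
If $n$ is a prime power which does not divide $k$, then $\Sigma_n(W, J_k)$ is not fully split.
\end{proposition}
\begin{proof}
If $W = \Omega$, set $Q = S^4$. Then in either case $\Sigma_n(W, J_k)$ is a subset of the branched cover of $(Z \# Q, J_k)$. By (\ref{equ:cover}) this cover is
\[
V = Q' \# Z^0 \# \cdots \# Z^{n-1}, \qquad Q' = \Sigma_n(J) \# nQ,
\]
and $Q'$ is negative by Lemma \ref{lem:qhs}. The arc $\alpha_j$ runs from $Y_-^j$ to $Y_+^{j+k}$. So $\alpha_0$ starts on $Y_-^0$ and $\alpha_{-k}$ finishes on $Y_+^0$. These two arcs are different, because $n$ does not divide $k$. Write $T_j$ for the lift of $T$ containing $\alpha_j$.

Take a short segment $\rho \subset \Int R$ in the collar direction, disjoint from $J_k$ and converging to an interior point of the neck. It is a proper ray in $\Int W$. The covering group permutes its $n$ lifts freely, so they represent the $n$ ends of $\Int \Sigma_n(W, J_k)$, and exactly one lift $\rho_j$ converges to a point of $T_j$.

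Suppose that a smooth $3$-sphere $\Theta \subset \Int \Sigma_n(W, J_k)$ separates the ends represented by $\rho_0$ and $\rho_{-k}$. Join these two rays to form a proper line transverse to $\Theta$. It meets $\Theta$ an odd number of times. Extend the line inside $T_0$ to $Y_-^0$ and inside $T_{-k}$ to $Y_+^0$. This adds no intersections with $\Theta$, so we obtain a path in $V$ from $Y_-^0$ to $Y_+^0$ which meets $\Theta$ an odd number of times. Since $b_1(V) = 0$, the sphere $\Theta$ separates $V$. It therefore separates $Y_-^0$ from $Y_+^0$, contradicting Lemma \ref{lem:copies}.
\end{proof}

\section{Exotic embedded spheres and exotic group actions}\label{sec:exotic}

We now take $Z$ to be the cobordism of Theorem \ref{thm:exist}, with an orientation preserving embedding $Z \subset \R^4$, and let $M$, $\Omega$ and $J_k$ be as in Section \ref{sec:top}.

\begin{proof}[Proof of Theorem \ref{thm:main}]
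Choose $\alpha$ to be $\{y\} \times [0,1]$ for a point $y \in Y$ away from $K$. Then $M$ is obtained by attaching one $2$-handle to the product of a punctured homology sphere with an interval. It is simply connected and has the homology of $S^2$, so it is homotopy equivalent to $S^2$.

Part (1) is Corollary \ref{cor:top}. Part (3) follows from (K3), because $\Int H \subset Z \subset \R^4$.

For part (2), suppose that a diffeomorphism of $W$ takes $J_k$ to $J_l$. After an isotopy we may assume that it is a linear isometry between the normal disc bundles. It then lifts to a diffeomorphism $\Sigma_n(W, J_k) \to \Sigma_n(W, J_l)$ for every $n$. By Propositions \ref{prop:split} and \ref{prop:nonsplit}, a prime power $n$ divides $k$ if and only if $\Sigma_n(W, J_k)$ is fully split, and similarly for $l$. So the non-negative integers $k$ and $l$ are divisible by the same prime powers, which forces $k = l$.
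\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:unknot}]
Let $J$ be the trivial knot. By Theorem \ref{thm:main} (1), every $J_k$ is topologically unknotted in $\Omega$. Any two smoothly unknotted spheres in a connected $4$-manifold are smoothly isotopic as unoriented submanifolds. So by Theorem \ref{thm:main} (2), no $J_k$ with $k \ge 1$ is smoothly unknotted in $M$ or in $\Omega$, and these spheres are pairwise inequivalent.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:actions}]
For $r \ge 0$, Proposition \ref{prop:split} identifies $\Sigma_n(W, J_{nr})$ with $\Sigma_n(J) \# nW$. The covering transformations thus define a smooth action $\sigma_r$ of $\Z_n$ on this fixed manifold. Since $J_0$ is a local copy of $J$, we may take $\sigma_0$ to be the standard action.

By Corollary \ref{cor:top} there is a homeomorphism $(W, J_{nr}) \to (W, J_0)$ preserving the orientations of both $W$ and the knot. It lifts to a homeomorphism conjugating $\sigma_r$ to $\sigma_0$.

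Suppose that a diffeomorphism conjugates $\sigma_r$ to $\sigma_s$. By uniqueness of invariant tubular neighbourhoods \cite[Theorem VI.2.6]{bre}, we may assume that it is a linear isometry between the normal disc bundles of the fixed spheres. It then descends to a diffeomorphism $(W, J_{nr}) \to (W, J_{ns})$, and Theorem \ref{thm:main} (2) gives $r = s$.

For the last assertion take $n = 2$ and $J$ trivial, so that $\Sigma_2(J) = S^4$.
\end{proof}

\begin{remark}
Let $J$ be trivial and let $W$ be $M$ or $\Omega$. Each $J_k$ is unknotted in $S^4 \supset W$, so the cover of $S^4$ branched over it is $S^4$ with a linear action. Hence a linear rotation of $S^4$ of order $n$ which fixes a $2$-sphere has infinitely many invariant domains that are diffeomorphic and equivariantly homeomorphic, but pairwise not equivariantly diffeomorphic.
\end{remark}

\begin{remark}\label{rem:limits}
The sphere $J_1$ lies in no smooth $4$-ball in $M$, since otherwise $\Sigma_2(M, J_1)$ would be fully split. Thus $\Omega$ is not diffeomorphic to $\R^4$, and the method says nothing about knots in the standard $\R^4$. Sections \ref{sec:top} and \ref{sec:covers} apply to any inseparable cobordism. One with $H_2(Z) = 0$ would make $M$ compact and contractible. We do not know whether such a cobordism exists.
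\end{remark}

\end{document}
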